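# The area law for the vacuum mutual information of free fields, and finiteness from nuclearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu proved that the vacuum mutual information of two separated regions is finite for free fermions in every dimension. We determine its exact leading behaviour as the regions approach each other. For the Dirac and scalar fields, with any mass, in any space dimension $d\ge2$, and for Lipschitz regions, it equals $\kappa\,\mathrm{Area}\,\varepsilon^{1-d}+o(\varepsilon^{1-d})$, where $\varepsilon$ is the gap. We also prove that the mutual information is finite in every local theory satisfying modular nuclearity or Buchholz–Wichmann nuclearity.

## 1. Introduction

The mutual information of two regions in the vacuum $\omega$ is the Araki relative entropy $I(A:B)=S(\omega\|\omega_A\otimes\omega_B)$. Xu [X1] proved that it is finite for free fermions and bounded, smooth, separated regions of $\mathbb R^d$. He asked for its singularity as the separation tends to zero, for a similar treatment of free bosons, and whether nuclearity implies finiteness.

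### Previous results

*Finiteness.* Panebianco and Wegener [PW] proved finiteness for hyperfinite algebras under modular $p$-nuclearity with $p<1$. Ceyhan and Faulkner [CF] gave bounds for balls in a conformal theory under $L^2$-nuclearity. Both hypotheses are stronger than modular nuclearity. Xu [X2], using [HT], proved finiteness for every conformal net on the circle. The bounds in [CF, X2] are logarithms of thermal partition functions, which for free conformal fields have volume order $\varepsilon^{-d}$. Hollands and Sanders [HS] used nuclearity to bound a smaller quantity, the relative entanglement entropy.

*Short distances.* In one space dimension the logarithmic singularity is known for chiral free fermions [LX] and for completely rational nets [X2]. For $d\ge2$, the area law and its coefficient were predicted by dimensional reduction; see Casini and Huerta [CH]. Abate and Martinek [AM] derive it by the replica method for massless fermions and spheres. The rigorous results I know of concern other quantities: an upper bound on the relative entanglement entropy of the Dirac field [HS], and an area law for the Dirac entropy with a momentum cutoff [FLS].

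### New results

Let $\Lambda_1,\Lambda_2\subset\mathbb R^d$ be disjoint nonempty open sets with Lipschitz boundaries, with $\Lambda_1$ bounded. Let $|\Gamma|$ be the $(d-1)$-dimensional measure of $\Gamma=\partial\Lambda_1\cap\partial\Lambda_2$. Fix $a,b\ge0$ with $a+b=1$, and put
$$A_\varepsilon=\{x\in\Lambda_1:\operatorname{dist}(x,\partial\Lambda_1)>a\varepsilon\},\qquad B_\varepsilon=\{x\in\Lambda_2:\operatorname{dist}(x,\partial\Lambda_2)>b\varepsilon\}.$$

**Theorem 1 (area law).** *Let $d\ge2$ and $m\ge0$. Consider the $N$-component Dirac field of mass $m$, or the real scalar field of mass $m$, for which we set $N=2$. Then*
$$\lim_{\varepsilon\to0}\varepsilon^{d-1}I(A_\varepsilon:B_\varepsilon)=\kappa\,|\Gamma|,\qquad \kappa=\frac N2\int_{\mathbb R^{d-1}}I_1(|k|)\,\frac{dk}{(2\pi)^{d-1}},$$
*and $0<\kappa<\infty$. Here $I_1(\mu)$ is the mutual information of $(1,\infty)$ and $(-\infty,0)$ in one space dimension, for the two-component Dirac field, respectively the scalar field, of mass $\mu$.*

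By monotonicity, $I(A:B)<\infty$ for both fields whenever $A,B$ are open, $A$ is bounded, and $\operatorname{dist}(A,B)>0$.

For the second theorem, recall that a linear map $\Theta$ from a von Neumann algebra to a Hilbert space is *nuclear* if $\Theta=\sum_j\varphi_j(\cdot)\xi_j$ with $\sum_j\|\varphi_j\|\|\xi_j\|<\infty$. The infimum of these sums is $\|\Theta\|_1$.

**Theorem 2 (nuclearity implies finiteness).** *Let $\mathcal A,\mathcal B$ be commuting von Neumann algebras. Let $\Omega$ be a unit vector, cyclic and separating for $\mathcal B$, with vector state $\omega$. In each case below, $a\otimes b\mapsto\omega(ab)$ extends to a normal state $\tilde\omega$ on $\mathcal A\bar\otimes\mathcal B$, and $I=S(\tilde\omega\|\omega_{\mathcal A}\otimes\omega_{\mathcal B})$ is finite.*

*(a) Let $\Delta$ be the modular operator of $(\mathcal B',\Omega)$. If $\Xi(a)=\Delta^{1/4}a\Omega$ is nuclear on $\mathcal A$, then $I\le2\log\|\Xi\|_1+8$.*

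*(b) Let $H\ge0$ be self-adjoint with $H\Omega=0$, and let $e^{itH}\mathcal Ae^{-itH}$ commute with $\mathcal B$ for $|t|<\varepsilon$. Suppose the maps $\Theta_\beta(a)=e^{-\beta H}a\Omega$ on $\mathcal A$ satisfy $\|\Theta_\beta\|_1\le\exp((\beta_0/\beta)^q)$ for $0<\beta\le\varepsilon$, where $\beta_0,q>0$. Then $I\le C_{q,q'}(1+(\beta_0/\varepsilon)^{q'})$ for every $q'>q$.*

To my knowledge, Theorem 1 is the first proof of the area law for Araki's mutual information in dimension $d\ge2$. Theorem 2(a) reaches the endpoint $p=1$ excluded in [PW] and needs no hyperfiniteness. We do not claim an area law for interacting fields. We also leave open Xu's question whether the split property alone implies finiteness.

### Standard facts

From [OP, Ch. 5] we use monotonicity of relative entropy, its convergence along increasing subalgebras with weakly dense union, and the following two statements about normal states.

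* If $E:\mathcal M\to\mathcal N$ is a faithful normal conditional expectation, then
$$S(\varphi\|\sigma\circ E)=S(\varphi|_{\mathcal N}\|\sigma)+S(\varphi\|\varphi\circ E).\tag{1}$$
* Kosaki's formula holds. With $x(t)$ ranging over $\mathcal M$-valued step functions and $y=1-x$,
$$S(\varphi\|\tau)=\sup_{n,x}\Big\{\log n-\int_{1/n}^\infty\big[\varphi(y(t)^*y(t))+t^{-1}\tau(x(t)x(t)^*)\big]\frac{dt}t\Big\}.\tag{2}$$

The singular numbers of a bounded operator are $s_j(T)=\sup_{\dim L=j}\min_{v\in L,\|v\|=1}\|Tv\|$. The quantity $\sum_js_j(T)^{1/2}$ is subadditive in $T$ (the Rotfel'd–McCarthy inequality). Inner products are linear in the second variable, and $\mathbb B(x,r)$ is an open ball.

## 2. A determinant formula

In this section we also allow $d=1$ with $m>0$. Let $\mathfrak h=L^2(\mathbb R^d;\mathbb C^N)$, and let $\mathsf e$ be the Fourier multiplier $(|k|^2+m^2)^{1/2}$. We treat both fields with the following notation, where $-1<u<1$.

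| | $V$ | $D$ | $M$ | $\lambda(u)$ | $d\nu(u)$ |
|---|---|---|---|---|---|
| scalar | $\operatorname{diag}(\mathsf e^{-1/2},\mathsf e^{1/2})$ | $\begin{pmatrix}0&i\\-i&0\end{pmatrix}$ | $1$ | $1$ | $du/4$ |
| Dirac | $1$ | $(\alpha\cdot k+\beta m)/\mathsf e$ | $D$ | $u$ | $du/(2u^2)$ |

Here $\alpha_1,\dots,\alpha_d,\beta$ are anticommuting Hermitian unitaries. In both cases $D$ is a self-adjoint unitary. We write $V_m$ when the mass matters.

The time-zero field $\Phi(F)$ is linear in $F\in C_c^\infty(\mathbb R^d;\mathbb C^N)$. For the scalar field, $\Phi(f,g)=\phi(f)+\pi(g)$. The vacuum is the quasi-free state, gauge invariant in the Dirac case, with
$$\omega(\Phi(F)^*\Phi(F'))=\tfrac12\langle VF,(1+D)VF'\rangle .$$

Let $A,B$ be open sets at positive distance. The product state on the Weyl or CAR algebra of $A\cup B$ is the quasi-free state obtained by deleting the two-point function between $A$ and $B$. The relative entropy $I(A:B)$ can be computed in any representation in which both states are normal. We use the direct sum of their GNS representations.

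Let $\mathfrak h_O$ be the closure of $VC_c^\infty(O)$, and let $E_O$ be the orthogonal projection onto it. Put
$$K=E_AME_B,\qquad R_O=(1+uE_ODE_O)^{-1},\qquad X_u=\lambda(u)R_A^{1/2}KR_B^{1/2}.$$
For the scalar field $VDV=D$, so $E_ADE_B=0$. For the Dirac field $E_AE_B=0$. In both cases, therefore, $E_A(1+uD)E_B=\lambda(u)K$.

The inner product $(v,v')_u=\langle v,(1+uD)v'\rangle$ satisfies
$$(1-|u|)\|v\|^2\le\|v\|_u^2\le2\|v\|^2.\tag{3}$$
The map $R_O^{1/2}$ is unitary from $\mathfrak h_O$ to $(\mathfrak h_O,(\cdot,\cdot)_u)$. Hence
$$s_j(X_u)=s_j(P_A^uP_B^u),\tag{4}$$
where $P^u_O$ is the projection onto $\mathfrak h_O$, and both the projections and the singular numbers on the right refer to $(\cdot,\cdot)_u$.

The next formula is a quantum analogue of the Gelfand–Yaglom formula for Gaussian processes. For fermions it is a variant of the resolvent formulas in [CH, LX, X1].

**Lemma 3.** *As an identity in $[0,\infty]$,*
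$$I(A:B)=\int_{-1}^1\sum_{l\ge1}\frac1l\operatorname{Tr}(X_uX_u^*)^l\,d\nu(u).$$

*Proof.* First restrict the components of the test functions to finite-dimensional spaces spanned by real functions in $C_c^\infty(A)$ and $C_c^\infty(B)$. The resulting algebra is a type I factor. On it the relative entropy is $S_A+S_B-S_{AB}$, a combination of finite von Neumann entropies.

Let $G_A(u),G_B(u),G_{AB}(u)$ be the Gram matrices of $(V\cdot,V\cdot)_u$. Use symplectic bases for the scalar field and orthonormal bases for the Dirac field. By the Schur complement formula,
$$\frac{\det G_{AB}}{\det G_A\det G_B}=\prod_j(1-s_j(u)^2),$$
where $s_j(u)$ are the numbers (4) for the finite-dimensional subspaces.

For the scalar field, Williamson's normal form gives $\det G(u)=\prod_x(x^2-u^2)$, where $x\ge1$ runs over the symplectic eigenvalues. Each contributes the entropy
$$\tfrac{x+1}2\log\tfrac{x+1}2-\tfrac{x-1}2\log\tfrac{x-1}2=1-\log2+\tfrac14\int_{-1}^1\log(x^2-u^2)\,du.$$
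For the Dirac field, $\det G(u)=\prod_x(1+ux)$, where $x\in[-1,1]$ runs over the eigenvalues of the compression of $D$. Each contributes
$$-\tfrac{1+x}2\log\tfrac{1+x}2-\tfrac{1-x}2\log\tfrac{1-x}2=\log2+\tfrac12\int_0^1\log(1-u^2x^2)\,\frac{du}{u^2},$$
as one sees by comparing power series. The constants cancel in $S_A+S_B-S_{AB}$, which thus equals $-\int\sum_j\log(1-s_j(u)^2)\,d\nu$.

Now let the finite-dimensional spaces increase so that their images become dense in $\mathfrak h_A$ and $\mathfrak h_B$. The algebras have weakly dense union, so the relative entropies converge to $I(A:B)$. The products of projections are increasing compressions of $P_A^uP_B^u$ and converge to it strongly. Hence $s_j(u)\uparrow s_j(X_u)$. Monotone convergence and the series for $-\log(1-s^2)$ finish the proof. ∎

## 3. Local estimates

From now on $d\ge2$. Then $|k|^{-1}$ is locally integrable, so $V_m^{\pm1}F\in\mathfrak h$ for test functions $F$, and $V_m^{\pm1}F\to V_0^{\pm1}F$ as $m\to0$. The space $VC_c^\infty$ is dense in $\mathfrak h$.

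### Multiplication operators

For real $\chi\in C_c^\infty$ define $[\chi]VF=V(\chi F)$. For the Dirac field this is multiplication by $\chi$. For the scalar field it has two mutually adjoint components. The second is unitarily equivalent to multiplication by $\chi$ on the completion of $C_c^\infty$ in the norm $\|f\|_{(m)}=\|\mathsf e^{1/2}f\|$.

Uniformly in $m$,
$$\|f\|_{(m)}^2\asymp\iint\frac{|f(x)-f(y)|^2}{|x-y|^{d+1}}\,dx\,dy+m\|f\|^2.$$
Consequently
$$\|\chi f\|_{(m)}^2\le C\|\chi\|_\infty^2\|f\|_{(m)}^2+C\int W_\chi|f|^2,\qquad W_\chi(x)=\int\frac{|\chi(x)-\chi(y)|^2}{|x-y|^{d+1}}\,dy.\tag{5}$$
The Sobolev inequality $\|f\|_{L^{2d/(d-1)}}\le C\|f\|_{(0)}$ and Hölder's inequality give
$$\int W|f|^2\le C\|W\|_{L^d}\|f\|_{(m)}^2.\tag{6}$$

If $\chi$ is supported in $\mathbb B(0,1)$, then $W_\chi\le C\|\chi\|_{C^1}^2(1+|x|)^{-d-1}$. So $\|[\chi]\|\le C\|\chi\|_{C^1}$, uniformly in $m$. Testing on the vectors $V_mF$ shows that $[\chi]$ converges strongly as $m\to0$. So does $[\chi]^*$, which has the same components in the opposite order. Also $D$ converges strongly.

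All these objects are covariant under translations and dilations. Taking $r$ as the unit of length replaces $m$ by $mr$. It also multiplies $V$ by a constant diagonal matrix, which affects neither $E_O$ nor $[\chi]$.

Fix a real $\psi\in C_c^\infty(\mathbb B(0,1))$ equal to $1$ on $\mathbb B(0,1/2)$, and put $L=2d+2$. For real $\varphi\in C_c^\infty(\mathbb B(0,1/3))$ let
$$T_m(\varphi)=[\varphi]^*M(1-[\psi]).$$

**Lemma 4.**

*(a) For $0\le m\le m_0$, we have $s_j(T_m(\varphi))\le C_{m_0}\|\varphi\|_{C^L}\,j^{-2-1/d}$.*

*(b) If $m_i\to0$, $\varphi_i\to\varphi$ in $C^L$, and $Y_i\to Y$ strongly, then $\operatorname{Tr}(T_{m_i}(\varphi_i)Y_i)\to\operatorname{Tr}(T_0(\varphi)Y)$.*

*Proof.* (a) For $v=VF$ we have $T_m(\varphi)v=V^{-1}(\varphi g)$, where $g=VMV(1-\psi)F$. We claim that
$$\|g\|_{C^L(\mathbb B(0,1/3))}\le C\|v\|.$$
Split $g$ with a cutoff $\eta(k)\in C_c^\infty$ equal to $1$ near $k=0$.

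The low-frequency part is $\eta V\,M(1-[\psi])v$. Its Fourier transform has fixed compact support. It has $L^1$ norm at most $C\|v\|$, because $\eta V$ is bounded in $L^2(dk)$. This bounds all derivatives of this part.

The multiplier $(1-\eta)VMV$ is a smooth symbol of order at most one, uniformly for $m\le m_0$. Its kernel $\mathsf k$ is therefore smooth and rapidly decreasing, with all derivatives, on $|x|\ge1/6$. For $|x|\le1/3$, the derivatives of the high-frequency part are
$$\int\partial^\alpha\mathsf k(x-y)(1-\psi(y))F(y)\,dy.$$
Each component has the form $\langle h,F\rangle=\langle V^{-1}h,v\rangle$, with $h$ in a bounded subset of Schwartz space. This proves the claim.

We can now factor $T_m(\varphi)=V_m^{-1}\iota S_m$, with Sobolev spaces taken on $\mathbb B(0,1/3)$:

* $S_m:\mathfrak h\to H_0^L$, $v\mapsto\varphi g$, has norm at most $C\|\varphi\|_{C^L}$;
* the inclusion $\iota:H^L_0\to H^1_0$ has $s_j(\iota)=O(j^{-(L-1)/d})$;
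* $V_m^{-1}:H_0^1\to\mathfrak h$ is uniformly bounded.

This gives (a).

(b) By (a) and linearity we may take $\varphi_i=\varphi$. We know that $T_m(\varphi)\to T_0(\varphi)$ strongly. For test functions $F$ we have $\langle F,S_mv\rangle_{L^2}=\langle V_mF,T_m(\varphi)v\rangle$. With the uniform bound, this shows $S_m\to S_0$ weakly. Also $V_m^{-1}\to V_0^{-1}$ strongly on $H_0^1$. Thus $S_{m_i}Y_iV_{m_i}^{-1}$ is bounded and converges weakly. Since $\iota$ is trace class, $\operatorname{Tr}(\iota S_{m_i}Y_iV_{m_i}^{-1})$ converges to the required limit. ∎

### Convergence to a half-space

Let $\mathbb H$ be an open half-space and $\mathbb H'$ the interior of its complement. Write $O_i\to\mathbb H$ if every compact subset of $\mathbb H$ eventually lies in $O_i$ and every compact subset of $\mathbb H'$ is eventually disjoint from $O_i$.

**Lemma 5.** *If $O_i\to\mathbb H$ and $m_i\to0$, then $E_{O_i}$, formed with mass $m_i$, converges strongly to $E_{\mathbb H}$, formed with mass $0$.*

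*Proof.* For $F\in C_c^\infty(\mathbb H)$, eventually $V_{m_i}F\in\mathfrak h_{O_i}$. For $F\in C_c^\infty(\mathbb H')$, eventually $V_{m_i}^{-1}F\perp\mathfrak h_{O_i}$. So $E_{O_i}\to1$ on $\mathfrak h_{\mathbb H}$, and $E_{O_i}\to0$ on $V_0^{-1}C_c^\infty(\mathbb H')$. It remains to show that every $v$ orthogonal to the latter space lies in $\mathfrak h_{\mathbb H}$.

For such $v$, the tempered distribution $V_0^{-1}v$ is supported in $\overline{\mathbb H}$. Small translations and mollifications approximate $v$ in $\mathfrak h$. So we may assume that $V_0^{-1}v$ is smooth with support in $\mathbb H$. Then $[\psi(\cdot/R)]v\in V_0C_c^\infty(\mathbb H)$. The operators $[\psi(\cdot/R)]$ are uniformly bounded by scaling, and they tend to $1$ on $V_0C_c^\infty$ as $R\to\infty$. Hence $v\in\mathfrak h_{\mathbb H}$. ∎

### A continuous partition of unity

Let $\rho(x)=\operatorname{dist}(x,B)$. Fix a radial $\theta\in C_c^\infty(\mathbb B(0,1/4))$ with $\theta\ge0$ and $\theta=1$ on $\mathbb B(0,1/8)$. On $\{\rho>0\}$ define
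$$w(x)=\int_{\rho>0}\theta\Big(\frac{x-z}{\rho(z)}\Big)\frac{dz}{\rho(z)^d},\qquad\varphi_z(x)=\frac1{w(x)}\,\theta\Big(\frac{x-z}{\rho(z)}\Big).$$
The integrand vanishes unless $\frac34\rho(z)\le\rho(x)\le\frac54\rho(z)$. Its $\theta$-factor is $1$ when $|x-z|<\rho(x)/9$. Hence $w\asymp1$ and $|\partial^\alpha w|\le C_\alpha\rho^{-|\alpha|}$. The rescaled functions $\varphi_z(z+\rho(z)\,\cdot)$ are therefore uniformly bounded in $C^L$.

Put
$$K_z=E_A[\varphi_z]^*ME_B,\qquad Z=\{z:\operatorname{dist}(z,A)<\rho(z)/4\}.$$
Then $K_z=0$ off $Z$. The function $\psi_z=\psi((\cdot-z)/\rho(z))$ vanishes on $B$, so
$$K_z=E_A\,[\varphi_z]^*M(1-[\psi_z])\,E_B.\tag{7}$$
By Lemma 4(a) and scaling, the trace norm of $K_z$ is uniformly bounded as long as $m\rho(z)$ is bounded. Finally, $\int_Z\varphi_z\,\rho(z)^{-d}dz=1$ on $A$. So for $F\in C_c^\infty(A)$ and $v\in\mathfrak h$,
$$\langle VF,Kv\rangle=\int_Z\langle VF,K_zv\rangle\,\frac{dz}{\rho(z)^d},\tag{8}$$
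and the integrand has compact support in $\{\rho>0\}$.

## 4. Bounds of area order

Take $A=A_\varepsilon$ and $B=B_\varepsilon$ with $\varepsilon$ small. Write $n=\varepsilon^{1-d}$ and $\delta(x)=\operatorname{dist}(x,\partial\Lambda_1)$. Constants may depend on $\Lambda_1,\Lambda_2$ and the field, but not on $\varepsilon$, $j$ or $u$. Multiscale Schatten estimates of the kind used in Lemma 6 are familiar from work on fermionic entropies, for example [FLS].

On $A$ we have $\rho\ge\max(\varepsilon,\delta)$, and $\rho$ is bounded uniformly in $\varepsilon$. Each $z\in Z$ lies within $\rho(z)/4$ of a point of $A$. It follows that $Z$ is uniformly bounded and that
$$\varepsilon+\delta(z)\le3\rho(z)\le C\qquad(z\in Z).\tag{9}$$

Fix a cube $Q_0$ containing all the sets $Z$ and the $2$-neighbourhood of $\Lambda_1$. For $0<r\le1$, subdivide $Q_0$ dyadically, stopping at a cube $Q$ as soon as
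$$\operatorname{diam}Q\le\big(r+\operatorname{dist}(Q,\partial\Lambda_1)\big)/100.$$
Call the resulting partition $\mathcal Q_r$. Comparing a cube with its parent gives
$$100\operatorname{diam}Q\le r+\delta(x)\le202\operatorname{diam}Q\qquad(x\in Q\in\mathcal Q_r).\tag{10}$$
Since $\partial\Lambda_1$ is Lipschitz, $|\{x\in Q_0:\delta(x)<t\}|\le Ct$. As $d\ge2$, we obtain
$$\#\mathcal Q_r\le C\int_{Q_0}(r+\delta)^{-d}\le Cr^{1-d}.\tag{11}$$

**Lemma 6.** $s_j(K)\le C(n/j)^2$.

*Proof.* For each $Q\in\mathcal Q_\varepsilon$ meeting $Z$, pick $z_Q\in Q\cap Z$ and put $\varphi_Q=\int_{Q\cap Z}\varphi_z\,\rho(z)^{-d}dz$. By (9) and (10), $\operatorname{diam}Q\le0.03\,\rho(z_Q)$. So $\varphi_Q$ is supported in $\mathbb B(z_Q,\rho(z_Q)/3)$, and it is uniformly bounded in $C^L$ after rescaling by $\rho(z_Q)$.

The $\varphi_Q$ sum to $1$ on $A$, so $K=\sum_QE_A[\varphi_Q]^*ME_B$. Insert $1-[\psi_{z_Q}]$ as in (7). By Lemma 4(a), each summand has $\sum_js_j^{1/2}\le C$. Subadditivity and (11) give $\sum_js_j(K)^{1/2}\le Cn$, which implies the claim. ∎

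We must also control how close the $s_j(X_u)$ come to $1$. This is the main additional difficulty for the scalar field.

**Lemma 7.** $1-s_j(X_u)\ge c\,(1-|u|)/(1+n/j)$, *with $c>0$.*

*Proof.* Let $\delta_s$ be the signed distance to $\partial\Lambda_1$, positive inside. Mollify the indicator of $\{\delta_s>(a-b)\varepsilon/2\}$ at radius $\varepsilon/2$. The resulting $\chi$ takes values in $[0,1]$, equals $1$ on $A$, and equals $0$ on $B$. It satisfies $|\nabla\chi|\le C/\varepsilon$ and is locally constant on $\{\delta>\varepsilon\}$. We claim
$$s_j([\chi])^2\le C(1+n/j).\tag{12}$$

For the Dirac field $\|[\chi]\|\le1$, so consider the scalar field. The properties of $\chi$ give $W_\chi\le C/(\varepsilon+\delta)$ on $Q_0$, and $W_\chi\le C(1+|x|)^{-d-1}$ off $Q_0$. By (5) and (6),
$$\|[\chi]\|^2\le C/\varepsilon\le Cn.$$

Let $\varepsilon\le r\le1$, and suppose $f$ has mean zero on every $Q\in\mathcal Q_r$. Then
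$$\int_Q|f|^2=\frac1{2|Q|}\iint_{Q\times Q}|f(x)-f(y)|^2\le C\operatorname{diam}Q\iint_{Q\times Q}\frac{|f(x)-f(y)|^2}{|x-y|^{d+1}}.$$
By (10), $W_\chi\operatorname{diam}Q\le Cr/\varepsilon$ on $Q$. Sum over $Q$, and use (6) off $Q_0$. Then (5) yields $\|\chi f\|_{(m)}^2\le C(r/\varepsilon)\|f\|_{(m)}^2$.

These $f$ form a subspace of codimension at most $\#\mathcal Q_r$, and the two components of $[\chi]$ have the same singular numbers. By (11), there is $C_1$ such that
$$s_j([\chi])^2\le Cr/\varepsilon\quad\text{whenever }j\ge C_1r^{1-d}.$$
For $j\ge C_1$, choose $r=\max(\varepsilon,(C_1/j)^{1/(d-1)})$. For $j<C_1$, use the norm bound. This proves (12).

Write $s_i=s_i(X_u)$. We may assume $s_j>0$. Since $X_u$ is compact, (4) provides $(\cdot,\cdot)_u$-orthonormal families $\xi_1,\dots,\xi_j\in\mathfrak h_A$ and $\eta_1,\dots,\eta_j\in\mathfrak h_B$ with $(\xi_i,\eta_{i'})_u=s_i\delta_{ii'}$. For $v=\sum c_i(\xi_i-\eta_i)$ we have $[\chi]v=\sum c_i\xi_i$. Therefore
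$$\|[\chi]v\|_u^2=\sum|c_i|^2,\qquad\|v\|_u^2\le2(1-s_j)\sum|c_i|^2.$$
These $v$ form a $j$-dimensional space. So (3) gives $4(1-s_j)\,s_j([\chi])^2\ge1-|u|$. Now apply (12). ∎

**Proposition 8.**
$$\varepsilon^{d-1}\sum_{l\ge1}l^{-3/4}\operatorname{Tr}(X_uX_u^*)^l\le C\lambda(u)^2(1-|u|)^{-3/4}.$$
*The right side is $\nu$-integrable.*

*Proof.* Put $h=1-|u|$ and $t=j/n$. We have $s_j(X_u)\le1$, $s_j(X_u)\le|\lambda|s_j(K)/h$, and $\|K\|\le1$. Treating $|u|\le1/2$ and $|u|>1/2$ separately, Lemma 6 gives
$$s_j(X_u)\le C|\lambda|\min(1,h^{-1}t^{-2}).$$
For $0\le s<1$ we have $\sum_ll^{-3/4}s^{2l}\le Cs^2(1-s)^{-1/4}$. Apply Lemma 7 and bound the sum over $j$ by the integral of a decreasing function. The left side of the proposition is then at most
$$C\lambda^2h^{-1/4}\int_0^\infty\min(1,h^{-2}t^{-4})(1+1/t)^{1/4}\,dt\le C\lambda^2h^{-3/4}.$$
Finally, $\lambda^2d\nu$ is a constant multiple of $du$ for both fields. ∎

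## 5. Proof of Theorem 1

Fix $u$ and $l\ge1$. For any pair of regions put
$$Y=R_BK^*R_A\,(KR_BK^*R_A)^{l-1}.$$
Then $Y=E_BYE_A$ and $\|Y\|\le(1-|u|)^{-2l}$. When $K$ is trace class,
$$\operatorname{Tr}(X_uX_u^*)^l=\lambda^{2l}\operatorname{Tr}(KY).\tag{13}$$
We localise only the factor $K$. The nonlocal factor $Y$ then needs only to converge strongly.

### Step 1: the flat model

Take mass $0$, $A^0=\{x_d>1\}$ and $B^0=\{x_d<0\}$. Mark the associated operators with a superscript $0$.

Apply the unitary Fourier transform in the first $d-1$ variables. The fibre of $\mathfrak h_{A^0}$ at $k\ne0$ is the closure of $V_{|k|}C_c^\infty((1,\infty))$. Indeed, every $V_0F$ with $F\in C_c^\infty(A^0)$ has its fibres there. Conversely, a vector orthogonal to all $V_0(f\otimes g)=\hat f(k)V_{|k|}g$ is orthogonal to that space in almost every fibre. The same holds for $B^0$.

For the Dirac field, $\alpha_d$ and $\sum_{i<d}\alpha_ik_i/|k|$ are anticommuting Hermitian unitaries. They are therefore equivalent to $N/2$ copies of a pair of Pauli matrices. So for both fields, the fibres $K^0(k)$ and $Y^0(k)$ consist of $N/2$ copies of the one-dimensional operators with mass $|k|$.

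Let $\mathcal F(r)=\operatorname{Tr}(K^0_zY^0)$ for $z=(y,r)$ with $r>0$. It is bounded, does not depend on $y$, and vanishes for $r<4/5$. We claim
$$\int_0^\infty\mathcal F(r)\frac{dr}{r^d}=\int\operatorname{Tr}\big(K^0(k)Y^0(k)\big)\frac{dk}{(2\pi)^{d-1}}.\tag{14}$$

The operator $T=\int_{4/5}^\infty K^0_{(0,r)}r^{-d}dr$ is trace class, and the left side of (14) is $\operatorname{Tr}(TY^0)$. Write $T=\sum_it_i|\xi_i\rangle\langle\eta_i|$ with unit vectors, $\xi_i\in\mathfrak h_{A^0}$, $t_i\ge0$ and $\sum t_i<\infty$. Define
$$T(k)=(2\pi)^{d-1}\sum_it_i|\xi_i(k)\rangle\langle\eta_i(k)|.$$
The trace norm of $T(k)$ is integrable, and
$$\operatorname{Tr}(TY^0)=(2\pi)^{1-d}\int\operatorname{Tr}(T(k)Y^0(k))\,dk.$$
It remains to show that $T(k)=K^0(k)$ almost everywhere.

Let $U_y$ denote the tangential translations. Take $\xi=V_0(f\otimes g)$, where $g\in C_c^\infty((1,\infty))$, and $f\in C_c^\infty(\mathbb R^{d-1})$ is nonzero with $\int f=0$. Then $\|\xi(k)\|$ is bounded and $\hat f\ne0$ almost everywhere. For every $v\in\mathfrak h$ with $\|v(k)\|$ bounded, (8) and Parseval's identity give
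$$\langle\xi,K^0v\rangle=\int\langle\xi,U_yTU_y^*v\rangle\,dy=\int\langle\xi(k),T(k)v(k)\rangle\,dk.$$
Hence $(K^0(k)-T(k))^*V_{|k|}g=0$ almost everywhere. Both $K^0(k)$ and $T(k)$ have range in the fibre of $\mathfrak h_{A^0}$. Letting $g$ run through a countable dense set shows that they are equal. This proves (14).

### Step 2: blowing up the boundary

Return to $A_\varepsilon,B_\varepsilon$. By (8),
$$\operatorname{Tr}(KY)=\int_Z\operatorname{Tr}(K_zY)\,\rho(z)^{-d}dz.$$
By (9), the integrand is at most $C_{u,l}(\varepsilon+\delta(z))^{-d}$ in modulus. The part outside a fixed neighbourhood of $\partial\Lambda_1$ is therefore $O(1)$, and it disappears after multiplication by $\varepsilon^{d-1}$.

Near $\partial\Lambda_1$, use a finite continuous partition of unity subordinate to charts in which $\Lambda_1=\{z_d>\gamma(y)\}$, with $\gamma$ Lipschitz. Let $\zeta$ be one of its functions. Substitute $z=p+\varepsilon te_d$, where $p=(y,\gamma(y))$. The contribution of $\zeta$ to $\varepsilon^{d-1}\operatorname{Tr}(KY)$ is
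$$\iint\zeta(z)\,1_Z(z)\operatorname{Tr}(K_zY)\,(\rho(z)/\varepsilon)^{-d}\,dt\,dy.\tag{15}$$
Since $\delta(z)\ge c\varepsilon|t|$, the integrand is dominated by $C_{u,l}(1+|t|)^{-d}$, with $y$ in a bounded set. We compute its pointwise limit.

If $p\notin\Gamma$, then $p\notin\overline{\Lambda_2}$. So $\rho(z)/\varepsilon\to\infty$ and the limit is $0$.

At almost every $p\in\Gamma$, both boundaries have tangent planes, by Rademacher's theorem. The sets $(\Lambda_i-p)/\varepsilon$ then converge to half-spaces, which are opposite because $\Lambda_1$ and $\Lambda_2$ are disjoint. With $\mathbf n$ the inner unit normal of $\Lambda_1$,
$$(A_\varepsilon-p)/\varepsilon\to\{x\cdot\mathbf n>a\},\qquad(B_\varepsilon-p)/\varepsilon\to\{x\cdot\mathbf n<-b\}.$$
Up to a rigid motion this is the flat model. A rotation only changes the choice of the $\alpha_i$, on which (14) does not depend.

In the rescaled picture the mass is $m\varepsilon\to0$. By Lemma 5, $E_A$ and $E_B$ converge strongly. Hence so do $K$ and $K^*$, and so do $R_A$ and $R_B$ by their Neumann series. Thus $Y\to Y^0$ strongly.

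The rescaled distance function converges locally uniformly to $\max(0,x\cdot\mathbf n+b)$. The point $z$ becomes $te_d$. Put $r=t\,\mathbf n_d+b$.

* If $r\le0$, then $\rho(z)/\varepsilon\to0$. By (9), eventually $z\notin Z$.
* If $r>0$, the rescaled $\varphi_z$ converges in $C^L$ to its flat counterpart, by dominated convergence in the integral defining $w$. It is eventually supported in $\mathbb B(te_d,r/3)$. In (7) we may use the fixed cutoff $\psi((\cdot-te_d)/r)$, since it eventually vanishes on the rescaled $B_\varepsilon$. Lemma 4(b) now gives $\operatorname{Tr}(K_zY)\to\mathcal F(r)$.

We have $dt=dr/\mathbf n_d$, and $dy/\mathbf n_d$ is surface measure. So (15) converges to $\int_\Gamma\zeta\cdot\int_0^\infty\mathcal F(r)r^{-d}dr$. Sum over the charts and use (13) and (14). We obtain
$$\lim_{\varepsilon\to0}\varepsilon^{d-1}\operatorname{Tr}(X_uX_u^*)^l=|\Gamma|\,\frac N2\int\operatorname{Tr}\big(X_{u,|k|}X_{u,|k|}^*\big)^l\frac{dk}{(2\pi)^{d-1}},\tag{16}$$
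where $X_{u,\mu}$ is the operator for the two half-lines and mass $\mu$.

### Step 3: summation

By Proposition 8, uniformly in $\varepsilon$,
$$\varepsilon^{d-1}\sum_{l\ge l_0}\frac1l\operatorname{Tr}(X_uX_u^*)^l\le C\,l_0^{-1/4}\lambda(u)^2(1-|u|)^{-3/4}.$$
We may therefore sum (16) with weights $1/l$ and then integrate against $\nu$ by dominated convergence. Lemma 3, in dimensions $d$ and $1$, and Tonelli's theorem give
$$\varepsilon^{d-1}I(A_\varepsilon:B_\varepsilon)\to\kappa|\Gamma|.$$

The limit is finite by Proposition 8. Taking a ball and its exterior shows $\kappa<\infty$.

In one dimension with mass $\mu>0$, the kernel of $\mathsf e^{-1}$ is the Bessel function $K_0(\mu|x|)/\pi>0$. So the two-point function between the half-lines is nonzero; for the Dirac field, note that $\operatorname{tr}(\beta D)=2\mu/\mathsf e$. The vacuum therefore differs from the product state. Hence $I_1(\mu)>0$ and $\kappa>0$. ∎

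## 6. Proof of Theorem 2

The idea is to compare $\tilde\omega$ with $\sigma\otimes\omega_{\mathcal B}$ for a well-chosen state $\sigma$, and to make the comparison only on projections. The use of the positive part $(\varphi-\gamma\tau)_+$ in the next lemma is suggested by Frenkel's integral formula for matrices [F].

**Lemma 9.** *Let $\varphi,\tau$ be normal states on a von Neumann algebra. If $\varphi(P)\le2c\,\tau(P)^{1/2}$ for all projections $P$, then $S(\varphi\|\tau)\le2\log c+8$.*

*Proof.* Taking $P=1$ shows $c\ge1/2$. For $\gamma>0$ let $\vartheta=(\varphi-\gamma\tau)_+$, with support projection $P$. Then $\varphi\le\gamma\tau+\vartheta$, and
$$\vartheta(1)\le2c\,\tau(P)^{1/2}-\gamma\tau(P)\le c^2/\gamma=:s^2.$$

Let $\zeta,\zeta_{\gamma\tau},\zeta_\vartheta$ be the GNS vectors of $\varphi,\gamma\tau,\vartheta$. The map $x\zeta_{\gamma\tau}\oplus x\zeta_\vartheta\mapsto x\zeta$ extends, by zero on the orthogonal complement, to a contractive intertwiner. Apply it to $\zeta_{\gamma\tau}\oplus0$ and to $0\oplus\zeta_\vartheta$. This gives $\zeta=\zeta_1+\zeta_2$ with
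$$\|x^*\zeta_1\|^2\le\gamma\tau(xx^*),\qquad\|\zeta_2\|\le s.$$
If $s\le1$ and $x+y=1$, then
$$1-s\le|\langle\zeta_1,y\zeta\rangle|+|\langle x^*\zeta_1,\zeta\rangle|\le(1+s)\varphi(y^*y)^{1/2}+(\gamma\tau(xx^*))^{1/2}.$$

Let $\mu(t)=\inf_{x+y=1}[\varphi(y^*y)+t^{-1}\tau(xx^*)]$, which lies in $[0,1]$. By Cauchy–Schwarz,
$$\mu(t)\ge\frac{(1-s)^2}{(1+s)^2+\gamma t},\qquad\text{so}\qquad1-\mu(t)\le4s+\frac{c^2t}{s^2}.$$
The last inequality is trivial for $s>1$. Choose $\gamma$ so that $s=(c^2t)^{1/3}$. Kosaki's formula (2) gives
$$S(\varphi\|\tau)\le\int_0^1\min\big(1,5(c^2t)^{1/3}\big)\frac{dt}t=3+\log(125c^2)\le2\log c+8.\qquad∎$$

**Proposition 10.** *Let $G$ be a bounded operator such that $\Theta(a)=Ga\Omega$ is nuclear on $\mathcal A$ and*
$$\omega(ab)=\langle\Omega,b\,\Theta(a)\rangle+\langle\Theta(a^*),b\Omega\rangle\qquad(a\in\mathcal A,\ b\in\mathcal B).\tag{17}$$
*Then the normal state $\tilde\omega$ exists, and $I\le2\log\|\Theta\|_1+8$.*

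*Proof.* Take a nuclear decomposition $\Theta=\sum\varphi_j(\cdot)\xi_j$. Every functional $\langle v,\Theta(\cdot)\rangle$ is normal. So we may replace each $\varphi_j$ by its normal part, which does not increase its norm. After normalising,
$$\Theta(a)=c\sum_jp_j\langle\eta_j',a\eta_j\rangle\,\xi_j.$$
Here $(p_j)$ is a probability vector, all vectors have norm one, and $\eta_j,\eta'_j$ lie in a standard representation of $\mathcal A$. The constant $c$ can be taken arbitrarily close to $\|\Theta\|_1$.

Define a normal functional on $\mathcal A\bar\otimes\mathcal B$ by
$$\Psi(x)=c\sum_jp_j\langle\eta_j'\otimes\Omega,\;x\,(\eta_j\otimes\xi_j)\rangle.$$
By (17), $\tilde\omega=\Psi+\Psi^*$ satisfies $\tilde\omega(a\otimes b)=\omega(ab)$. Thus $\tilde\omega(x^*x)\ge0$ on the algebraic tensor product. By Kaplansky's density theorem, $\tilde\omega$ is a normal state.

Let $\sigma=\sum_jp_j\langle\eta_j',\cdot\,\eta_j'\rangle$ and $\tau=\sigma\otimes\omega_{\mathcal B}$. For every projection $P$,
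$$\tilde\omega(P)\le2c\sum_jp_j\|P(\eta_j'\otimes\Omega)\|\le2c\,\tau(P)^{1/2}.$$
Lemma 9 gives $S(\tilde\omega\|\tau)\le2\log c+8$. Identity (1) with $E=\mathrm{id}\otimes\omega_{\mathcal B}$ gives $I\le S(\tilde\omega\|\tau)$. ∎

**Proof of Theorem 2(a).** Take $G=\Delta(1+\Delta)^{-1}$, and let $J$ be the modular conjugation. Then $GJ=J(1-G)$, $a^*\Omega=J\Delta^{1/2}a\Omega$, and $\Delta^{1/2}Jb\Omega=b^*\Omega$. Hence
$$\langle Ga^*\Omega,b\Omega\rangle=\langle Jb\Omega,\Delta^{1/2}(1-G)a\Omega\rangle=\langle\Omega,b(1-G)a\Omega\rangle.$$
This is (17). Moreover $\Theta=\Delta^{3/4}(1+\Delta)^{-1}\Xi$, so $\|\Theta\|_1\le\|\Xi\|_1$. Apply Proposition 10. ∎

**Proof of Theorem 2(b).** We obtain (17) by the device of Buchholz, D'Antoni and Fredenhagen [BDF], also used in [HS]. Rescale $H$ so that $\varepsilon=1$. Define $\alpha\in(0,1)$ by $q(1-\alpha)/\alpha=1-q/q'$.

Choose a real, even $g\in C_c^\infty((-1,1))$ with $g(0)=1$ and $\hat g(E)=O(e^{-|E|^{\alpha'}})$ for some $\alpha'\in(\alpha,1)$. A suitable Gevrey bump function has these properties. Put
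$$f(E)=\frac12-\frac1{2\pi}\int g(t)\frac{\sin Et}t\,dt.$$
Then $f(E)\to0$ as $E\to\infty$, and $f'$ is a multiple of $\hat g$. So $|f(E)|\le Ce^{-E^\alpha}$ for $E\ge0$.

For $|t|<1$, commutativity gives $\langle\Omega,be^{itH}a\Omega\rangle=\langle a^*\Omega,e^{-itH}b\Omega\rangle$. Taking odd parts in $t$,
$$\langle\Omega,b\sin(tH)a\Omega\rangle+\langle a^*\Omega,\sin(tH)b\Omega\rangle=0.$$
Integrate against $g(t)/t$ over $|t|>t_0$ and let $t_0\to0$. The truncated integrals are uniformly bounded functions of $E$, so the spectral theorem allows this limit. The result is (17) with $G=f(H)$.

Let $\beta_j=j^{\alpha-1}/2$ for $j\ge1$. Then
$$\Theta=\sum_{j\ge1}f(H)\,1_{[j-1,j)}(H)\,e^{\beta_jH}\,\Theta_{\beta_j},$$
and therefore
$$\|\Theta\|_1\le C\sum_{j\ge1}\exp\Big(-\tfrac12j^\alpha+(2\beta_0)^q(j^\alpha)^{1-q/q'}\Big).$$
By Young's inequality, the second term in the exponent is at most $\frac14j^\alpha+C\beta_0^{q'}$. Hence $\log\|\Theta\|_1\le C(1+\beta_0^{q'})$, with $C$ depending only on $q$ and $q'$. Apply Proposition 10 and undo the rescaling. ∎
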